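\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\pa{\partial}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\om{\omega}
\def\hh{\widehat h}
\def\hu{\widehat u}
\def\hv{\widehat v}
\def\hg{\widehat g}
\def\hf{\widehat f}
\def\hr{\widehat\rho}
\def\sH{\mathsf H}
\def\sU{\mathsf U}
\def\sA{\mathsf A}
\def\sB{\mathsf B}
\def\D{\mathcal D}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\I{\mathcal I}
\def\rr{\mathfrak r}
\def\LP{\mathrm{LP},T}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{The sharp regularity threshold for the stability of the Larson--Penston collapse}
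\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the regularity needed for the nonlinear radial stability of the Larson--Penston solutions of the isothermal Euler--Poisson system. Guo, Had\v zi\'c, Jang and Schrecker proved stability in a weighted $H^6$ topology. We show that it holds for perturbations small in $H^\sigma$ if and only if $\sigma$ exceeds the scaling exponent $\frac32$. The exact threshold is a Dini condition on $\pa_r(r\log\varrho)$ and $\pa_r(ru)$. Perturbations that are small in the Dini norm collapse at a nearby time and converge to the Larson--Penston profile. For every modulus of continuity that fails the Dini condition, there are arbitrarily small smooth perturbations whose classical solutions break down arbitrarily soon.

The proof reduces the system, centre included, to one scalar transport equation, and uses an exact Riccati identity along its characteristics. The mode stability theorem of the above authors is taken as an input.
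\end{abstract}

\tableofcontents

\section{Introduction and the main results}

A spherically symmetric, isothermal, self-gravitating gas with density $\varrho$ and velocity ${\bf u}=u\,{\bf x}/r$, $r=|{\bf x}|$, is governed by the Euler--Poisson system. With unit sound speed and $h:=\log(2\pi\varrho)$, the equations are
\begin{equation}\label{EP}
\pa_th+u\pa_rh+\pa_ru+\frac{2u}r=0,\qquad \pa_tu+u\pa_ru+\pa_rh+g=0,\qquad g=\frac2{r^2}\int_0^rz^2e^{h}\,dz .
\end{equation}
We prescribe data $(h_0,u_0)$ at $t=-1$.

Larson~\cite{La} and Penston~\cite{Pe} discovered numerically a family of self-similar solutions
\begin{equation}\label{LP}
h_{\LP}=-2\log(T-t)+\hh\Big(\frac r{T-t}\Big),\qquad u_{\LP}=\hu\Big(\frac r{T-t}\Big),
\end{equation}
whose central density becomes infinite at time $T$. These Larson--Penston (LP) solutions were constructed by Guo, Had\v zi\'c and Jang~\cite{GHJ}. Their nonlinear radial stability was proved by Guo, Had\v zi\'c, Jang and Schrecker~\cite{GHJS}, for perturbations small in a weighted Sobolev norm with six derivatives. It is suggested in \cite[Remark 8.4]{GHJS} that five would be enough for the same method. The scale-invariant Sobolev space for $(h,{\bf u})$ is $\dot H^{3/2}(\R^3)$. We close the gap between the two.

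\begin{theorem}[Informal statement]\label{T:INF}
The LP family is nonlinearly stable under radial perturbations of $(\log\varrho,{\bf u})$ that are small in $H^\sigma(\R^3)$ if and only if $\sigma>\frac32$. If the perturbations of $\pa_r(r\log\varrho)$ and $\pa_r(ru)$ are measured by a modulus of continuity $\om$, the family is stable if and only if
\[
\int_0^1\frac{\om(\tau)}\tau\,d\tau<\infty .
\]
\end{theorem}

Stability means here that the solution stays regular until it collapses, and converges to a member of \eqref{LP}. The precise statements are Theorems~\ref{T:MAIN} and~\ref{T:SHARP}. They allow finite mass and energy, and gradients that are unbounded at the centre.

Stability results for smooth implosions have so far been proved in spaces of high regularity. This is the case in \cite{GHJS}, in the finite-codimension theory of Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS}, and in the work of Chen, Shkoller and Vicol~\cite{CSV} on non-isentropic flows. Regularity can be decisive. Cicortas, Rodnianski and Sandine~\cite{CRS} showed that the known regular self-similar implosions of the isentropic Euler equations are unstable to shock formation near the sonic cone, below a threshold that may be arbitrarily high. For the LP solution, Ori and Piran~\cite{OP} observed that a small jump of the gradient along the sonic cone is damped. Their criterion appears below as the inequality $\gamma>0$. The obstruction that fixes our threshold is different: it is the focusing of sound waves at the centre. It rules out an endpoint result of the kind known for wave maps~\cite{DW}.

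The range $\sigma\le2$ lies below the general local theory of quasilinear wave equations~\cite{ST}. For a class of such equations in radial symmetry, well-posedness was proved in $H^2$ by Hidano, Wang and Yokoyama~\cite{HWY}, and for all $\sigma>\frac32$ by Wang~\cite{Wa}, by local energy estimates. The latter is the closest low-regularity result known to us. We use characteristics instead, and this gives access to the exact threshold.

\subsection{Main ideas and outline}

{\em Scalar formulation.} Extend $h$ evenly and $u$ oddly to $x\in\R$. In Section~\ref{S:SCALAR} we show that $f=\pa_x(xh)+x^{-1}\pa_x(x^2u)$ solves a single transport equation, and that $h$ and $u$ are averages of $f$. An unknown of this type was used for the self-gravitating scalar field by Christodoulou~\cite{Ch}. The only singular term is quadratic, and it is controlled along characteristics by the Dini norm of $f$. We also find a gradient variable that obeys an exact Riccati equation, in the spirit of Lax~\cite{Lax}; see also~\cite{CYZ}.

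{\em Linearised problem.} In Section~\ref{S:LIN} we prove that the linearised flow on continuous functions is a compact perturbation of a damped transport. Its relevant eigenfunctions are smooth, so the mode stability theorem of~\cite{GHJS} applies to it.

{\em Nonlinear analysis.} In Section~\ref{S:NL} we compare the solution along pairs of characteristics. Over a long step of self-similar time the Dini seminorm contracts, up to a multiple of the supremum norm. This is an inequality of Lasota--Yorke type~\cite{LY}, and it loses no derivatives. In Section~\ref{S:MAIN} we iterate it, select the collapse time, and treat the exterior by a maximum principle.

{\em Sharpness.} An incoming compression wave amplifies the finer waves that travel with it. In Section~\ref{S:SHARP} we show that a wave with a large Dini integral amplifies them so much that a small added pulse breaks. The last step is an incoming version of the mechanism of John~\cite{Jo}.

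\section{Precise formulation}

\subsection{The Larson--Penston profile and its mode stability}

We use two known results. Write $\hr=e^{\hh}$ and $\hv=y+\hu$.

\begin{theorem}[\cite{GHJ,GHJS22}; see {\cite[Theorem 2.1 and Appendices C.1, D.1]{GHJS}}]
The LP profile is smooth on $\R$, with $\hh$ even and $\hu$ odd, and it solves
\begin{equation}\label{ODE}
(y^2\hr\,\hv)'=y^2\hr,\qquad \hv\,\hu'+\hh'+\hg=0,\qquad \hg:=2\hr\,\hv .
\end{equation}
On $(0,\infty)$ the ratio $\hv/y$ increases from $\frac13$ to $1$, and $y^2\hr$ has a finite positive limit at infinity. The sonic point, defined by $\hv(y_*)=1$, satisfies
\begin{equation}\label{SONIC}
2<y_*<3,\qquad \hr(y_*)=1/y_*,\qquad \hh'(y_*)=\hu'(y_*)=-1/y_* .
\end{equation}
\end{theorem}

In particular $\hv'\ge\frac13$. By \eqref{ODE}, $\hu'=2(\hr\,\hv^2-\hv/y)/(1-\hv^2)$ and $\hh'=-\hv(\hu'+2\hr)$. Hence
\begin{equation}\label{FAR}
|\hu|+y^2|\hu'|+y^2|\hu''|+y|\hh'|+y^2|\hh''|\le C,\qquad y\ge1 .
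\end{equation}

\begin{theorem}[{\cite[Theorems 3.3, 3.4 and Lemma 3.18]{GHJS}}]\label{T:MODE}
Let $Y>y_*$. On pairs of smooth odd functions on $[-Y,Y]$, let
\[
{\bf L}(\theta,\phi)=\Big(\phi+\theta-\hv\theta',\ -\hv\phi'+\theta''+\big(\tfrac2y+\hh'\big)\theta'+\big(\tfrac{2\hg}y-\tfrac2{y^2}\big)\theta\Big).
\]
The only eigenvalue of $\bf L$ with nonnegative real part is $1$, and its generalised eigenspace is one-dimensional.
\end{theorem}

This is the operator of \cite[Lemma 3.1]{GHJS}, written in the variable $y$ by means of \cite[Lemma 2.6]{GHJS}. The proof of Theorem~\ref{T:MODE} is computer-assisted. We make no further use of a computer.

\subsection{Function spaces}

For a function $\vp$ on a compact interval, put
\[
\om_\vp(\tau)=\sup_{|x-x'|\le\tau}|\vp(x)-\vp(x')|,\qquad [\vp]_\D=\int_0^1\om_\vp(\tau)\frac{d\tau}\tau,\qquad \|\vp\|_\D=\|\vp\|_\infty+[\vp]_\D .
\]
The function $\om_\vp$ is subadditive. For a continuous pair $(h,u)$ with $u(0)=0$, define
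\[
\|(h,u)\|_{\X_R}=\|\pa_r(rh)\|_{\D[0,R]}+\|\pa_r(ru)\|_{\D[0,R]} .
\]
A {\em modulus} is a continuous, increasing, concave function $\om$ with $\om(0)=0$. The space $\X^\om_R$ is defined like $\X_R$, with $\sup_\tau\om_\vp(\tau)/\om(\tau)$ in place of $[\vp]_\D$. It embeds in $\X_R$ when $\om$ satisfies the Dini condition. Sobolev norms of $(h,u)$ always mean those of $(h,{\bf u})$ in three dimensions. By Lemma~\ref{L:SOB}, $H^\sigma(B_R)$ embeds in $\X_R$ for $\sigma>\frac32$.

\begin{definition}
A {\em regular solution} is a continuous pair $(h,u)$ with $u(t,0)=0$, which is $C^1$ and solves \eqref{EP} for $r>0$, and which on each compact subset of its domain satisfies $|\pa_rh|+|\pa_ru|+|u|/r\le K(r)$ for some $K\in L^1(dr)$.
\end{definition}

Every radial solution with positive density that is $C^1$ in three dimensions is regular.

\subsection{Statement of the main theorems}

\begin{theorem}[Stability in the Dini class]\label{T:MAIN}
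Fix $y_*<Y<R$. There are $\eps_0,\Omega,C>0$ with the following property. Let $h_0,u_0\in C[0,\infty)\cap C^1(0,\infty)$ satisfy $u_0(0)=0$ and
\[
\eps:=\|(h_0-\hh,u_0-\hu)\|_{\X_R}+\sup_{r\ge R}\big(|h_0'-\hh'|+|u_0'-\hu'|+|e^{h_0}-\hr|\big)\le\eps_0 .
\]
Then there is $T$ with $|T|\le C\eps$ such that \eqref{EP} has a unique regular solution on $[-1,T)\times[0,\infty)$ with these data. The differences $\tilde h=h-h_{\LP}$ and $\tilde u=u-u_{\LP}$ obey the following bounds.
\begin{enumerate}
\item[(a)] {\em (Pointwise convergence)} For $r\le R$,
\[
|\tilde h|+|\tilde u|+r|\pa_r\tilde h|+r|\pa_r\tilde u|\le C\eps\,(T-t+r)^\Omega .
\]
For $r\ge R$, $|\pa_r\tilde h|+|\pa_r\tilde u|+|e^h-e^{h_{\LP}}|\le C\eps$.
\item[(b)] {\em (Convergence in norm)} The rescaled difference $\Xi(t)=(\tilde h,\tilde u)(t,(T-t)\,\cdot\,)$ satisfies $\|\Xi(t)\|_{\X_Y}\le C\eps(T-t)^\Omega$.
\item[(c)] {\em (Higher norms need not be small)} If the initial perturbation belongs to $\X^\om_R$, then $\|\Xi(t)\|_{\X_Y^\om}=O((T-t)^\Omega)$. If it belongs to $H^\sigma(B_R)$ with $\sigma\in(\frac32,2)\cup\{2,3,\dots\}$, then $\|\Xi(t)\|_{H^\sigma(B_Y)}=O((T-t)^\Omega)$.
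\end{enumerate}
\end{theorem}

\begin{theorem}[Sharpness]\label{T:SHARP}
Let $\om$ be any modulus with $\int_0^1\om(\tau)\,d\tau/\tau=\infty$, and let $\eps>0$. There is a radial perturbation $(\tilde h_0,\tilde u_0)$, smooth on $\R^3$ and supported in $r\le2$, with
\[
\|(\tilde h_0,\tilde u_0)\|_{\X^\om_3}+\|(\tilde h_0,\tilde u_0)\|_{H^{3/2}(\R^3)}\le\eps,
\]
such that the data $(\hh+\tilde h_0,\hu+\tilde u_0)$ have no regular solution on $[-1,-1+\eps]\times[0,\infty)$.
\end{theorem}

Theorem~\ref{T:INF} follows from these two theorems and Lemma~\ref{L:SOB}.

\begin{remark}
Theorem~\ref{T:MAIN} admits tails of finite mass and energy, such as $h_0=\hh-\eps'r$, $u_0=\hu$ for large $r$, with $\eps'>0$ small. Part (a) corresponds to the Eulerian statement \cite[Theorem 2.22]{GHJS}. It needs no change of the radial variable, and it gives decay of the velocity perturbation as well. The proof of Theorem~\ref{T:SHARP} is local, so it is unaffected by changing the tail.
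\end{remark}

\begin{remark}
We do not determine the best rate $\Omega$, and we say nothing about weak solutions after breakdown. For non-integer $\sigma>2$, small $H^\sigma$ perturbations are covered by Theorem~\ref{T:MAIN}, but the Sobolev convergence in (c) is obtained only in $H^{\lfloor\sigma\rfloor}$.
\end{remark}

\section{Scalar formulation}\label{S:SCALAR}

\subsection{Two exact identities}

Extend $h$ evenly and $u,g$ oddly to $x\in\R$. Put
\[
w=h+u,\qquad \chi=u+\tfrac12h,\qquad A=xu_x-u,\qquad B=xw_x,\qquad f=B+2\chi .
\]
The even part of $f$ is $(xh)_x$ and its odd part is $(x^2u)_x/x$. Therefore
\begin{equation}\label{INV}
h=\sH f:=\frac12\int_{-1}^1f(px)\,dp,\qquad u=\sU f:=\frac12\int_{-1}^1p\,f(px)\,dp,
\end{equation}
and $A=\sA f:=f_{\rm odd}-3\sU f$, $B=\sB f:=f-\sH f-2\sU f$. Averaging does not increase moduli of continuity, so $\|(h,u)\|_{\X_R}\simeq\|f\|_{\D[-R,R]}$, and likewise for $\X_R^\om$. The operators $\sH,\sU$ are bounded on $C^j$, and $x\sH$, $x\sU$ map $C^j$ to $C^{j+1}$. With $o_f(x)=\osc_{[-|x|,|x|]}f$ we have
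\begin{gather}
|\sU f|+|\sA f|+|\sB f|+|x\pa_x\sH f|+|x\pa_x\sU f|\le Co_f(x),\label{AV1}\\
|\sH f(x)-\sH f(x')|+|\sU f(x)-\sU f(x')|\le C\frac{|x-x'|}{|x|}\,o_f(x),\qquad |x'|\le|x| .\label{AV2}
\end{gather}
The second bound follows from the first if $|x-x'|\le|x|/2$, and is immediate otherwise.

\begin{lemma}
Let $D=\pa_t+(1+u)\pa_x$. A smooth pair $(h,u)$ solves \eqref{EP} if and only if
\begin{equation}\label{F}
Df=-\frac{AB}x-2xe^h .
\end{equation}
In that case $\Lambda:=(2+B)e^\chi$ satisfies
\begin{equation}\label{RIC}
D\Lambda=-e^\chi\Big(\frac{B^2}{2x}+gB+2xe^h\Big)=-\frac{(\Lambda-2e^\chi)^2}{2xe^\chi}-g(\Lambda-2e^\chi)-2xe^{h+\chi},
\end{equation}
and
\begin{equation}\label{JAC}
2u_x=B/x+Du+g .
\end{equation}
\end{lemma}

\begin{proof}
System \eqref{EP} reads $Dh=h_x-u_x-2u/x$, $Du=u_x-h_x-g$. The second equation is \eqref{JAC}. Adding the two gives $Dw=-2u/x-g$, hence
\[
DB=(1+u)w_x-u_xB-2u_x+2u/x-xg_x .
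\]
Since $f=B+w+u$ and $xg_x+2g=2xe^h$, we obtain \eqref{F}. The converse holds because $(h,u)\mapsto f$ is a linear bijection. Finally $D\chi=A/x-B/(2x)-g$ and $D\Lambda=e^\chi(Df+B\,D\chi)$, which gives \eqref{RIC}.
\end{proof}

The factor $A$ in \eqref{F} contains $f(-x)$, the wave travelling in the opposite direction. In \eqref{RIC} this term has disappeared: the coefficients depend only on $x,h,u,g$. We will also use
\begin{equation}\label{DAB}
\pa_x\Big(\frac{AB}x\Big)=A_x\frac Bx+\frac Ax\Big(B_x-\frac Bx\Big).
\end{equation}
The local theory of \eqref{F} is collected in Appendix~\ref{A:LOC}.

\subsection{The perturbation equations}

Given $T$, let $s=\log\frac{1+T}{T-t}$ and $y=\frac x{T-t}\in I:=[-Y,Y]$. Let $\hf$ and $\widehat\chi$ be formed from $(\hh,\hu)$, and write
\[
f=-2\log(T-t)+\hf(y)+\vp(s,y).
\]
Set $c=1+\hv$, $a=\hu'-\hu/y$, $b=\hh'+\hu'$, $V=c+\sU\vp$ and ${\bf D}=\pa_s+V\pa_y$. Then \eqref{F} becomes
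\begin{equation}\label{PHI}
{\bf D}\vp=\mathcal K\vp+\mathcal N,
\end{equation}
where
\[
\mathcal K\vp=-a\sB\vp-b\sA\vp-\hf'\sU\vp-2y\hr\,\sH\vp,\qquad
\mathcal N=-\frac{\sA\vp\,\sB\vp}y-2y\hr\big(e^{\sH\vp}-1-\sH\vp\big).
\]

Next write $\Lambda=(T-t)^{-1}e^{\widehat\chi}(2+yb+\psi)$ and $\xi=\sU\vp+\frac12\sH\vp$. Then
\begin{equation}\label{PSIPHI}
\psi-\vp=(e^\xi-1)\vp+2\big((1-\xi)e^\xi-1\big)+yb(e^\xi-1).
\end{equation}
With $G=2y^{-2}\int_0^yz^2\hr\,(e^{\sH\vp}-1)\,dz$, identity \eqref{RIC} reads
\[
{\bf D}\psi+V(yb)'+(1+V\widehat\chi')(2+yb+\psi)=-e^\xi\Big[\frac{(yb+\sB\vp)^2}{2y}+(\hg+G)(yb+\sB\vp)+2y\hr e^{\sH\vp}\Big].
\]
In the terms linear in $\sB\vp$ we substitute $e^\xi\sB\vp=\psi-(2+yb)(e^\xi-1)$. This gives
\begin{equation}\label{PSI}
{\bf D}\psi+(d+\widehat\chi'\sU\vp+G)\psi=F(y,\sH\vp,\sU\vp,G)-Q,\qquad Q=e^\xi\frac{(\sB\vp)^2}{2y},
\end{equation}
where $d=1+c\widehat\chi'+b+\hg$ and $F$ is a smooth function. We have $F(y,0,0,0)=0$, because $\vp=0$ is a solution.

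The speed $c$ satisfies $c'\ge\frac13$ and vanishes only at $-y_*$. By \eqref{SONIC}, $b(-y_*)=0$ and $\hg(-y_*)=-2/y_*$. Hence
\[
\kappa:=c'(-y_*)=1-\frac1{y_*}>0,\qquad \gamma:=d(-y_*)=1-\frac2{y_*}>0 .
\]

\section{The linearised operator on continuous functions}\label{S:LIN}

Let $Z_s$ be the flow of $-c$. For $s\ge0$ it maps $I$ into itself, and $|Z_s(y)+y_*|\le2Ye^{-s/3}$. Therefore, uniformly in $s\ge0$ and $y\in I$,
\begin{equation}\label{FLOW}
\pa_yZ_s=\exp\Big(-\int_0^sc'(Z_{s'})\,ds'\Big)\simeq e^{-\kappa s},\qquad \exp\Big(-\int_0^sd(Z_{s'})\,ds'\Big)\simeq e^{-\gamma s}.
\end{equation}
Differentiating the first formula shows inductively that $|\pa_y^jZ_s|\le C_je^{-\kappa s}$ for $j\ge1$. So $L_0=-c\pa_y-d$ generates a strongly continuous semigroup on each $C^j(I)$, $j\ge0$, of norm at most $C_je^{-\gamma s}$. The same is true on any subinterval containing $-y_*$.

The linearisation of \eqref{PHI} is $L=-c\pa_y+\mathcal K$. Since $\mathcal K$ is bounded on each $C^j(I)$, $L$ generates a semigroup on $C(I)$ that preserves $C^\infty(I)$, and $C^\infty(I)$ is a core. Differentiating \eqref{LP} in $T$ shows that $\Gamma=2+y\hf'$ satisfies $L\Gamma=\Gamma$.

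\begin{proposition}\label{P:LIN}
There are $\Omega_1\in(0,\gamma)$ and a bounded projection $P\vp=\mathfrak a(\vp)\Gamma$ on $C(I)$, with $\mathfrak a(\Gamma)=1$ and commuting with $e^{sL}$, such that $\|e^{sL}(1-P)\|\le Ce^{-\Omega_1s}$.
\end{proposition}

\begin{proof}
{\em Step 1: Compactness.} Let $\mathcal T\vp=\vp+yb\,\xi$, and let $F_1\vp$ be the linearisation of $F(y,\sH\vp,\sU\vp,G)$ at $\vp=0$. Linearising \eqref{PSIPHI} and \eqref{PSI} gives $\mathcal TL=L_0\mathcal T+F_1$ on smooth functions, hence on the domain of $L$. Thus
\[
\mathcal Te^{sL}=e^{sL_0}\mathcal T+\int_0^se^{(s-s')L_0}F_1e^{s'L}\,ds' .
\]
The operator $\mathcal T-1$ maps $C(I)$ boundedly to $C^1(I)$. By \eqref{AV2},
\[
|F_1\vp(y)-F_1\vp(y')|\le C\|\vp\|_\infty|y-y'|^{1/2}|y|^{-1/2}.
\]
As $c(0)=1$, the integral $\int_0^s|Z_{s'}(y)|^{-1/2}ds'$ is bounded uniformly in $y$. So the Duhamel integral maps $C(I)$ boundedly to $C^{1/2}(I)$, and $e^{sL}-e^{sL_0}$ is compact.

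The essential growth bound of $e^{sL}$ is therefore at most $-\gamma$. By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, for each $\gamma'<\gamma$ the spectrum of $L$ in ${\rm Re}\,\lambda\ge-\gamma'$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(e^{-\gamma's})$ on the complementary spectral subspace. It remains to show that the generalised eigenfunctions with ${\rm Re}\,\lambda\ge0$ are multiples of $\Gamma$.

{\em Step 2: These eigenfunctions are smooth.} By induction along a Jordan chain we may assume that $(\lambda-L)\vp$ is smooth. Suppose $\vp\in C^j(I)$. The right side of
\[
(\lambda-L_0)\mathcal T\vp=F_1\vp+\mathcal T(\lambda-L)\vp
\]
is $C^j$ on $I$ and $C^{j+1}$ away from $0$. Away from $-y_*$ this is a regular ordinary differential equation, so $\mathcal T\vp$ is $C^{j+1}$ there. Near $-y_*$ the same follows from $(\lambda-L_0)^{-1}=\int_0^\infty e^{-\lambda s}e^{sL_0}ds$. Since $(\mathcal T-1)\vp\in C^{j+1}$, we get $\vp\in C^{j+1}(I)$.

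{\em Step 3: Identification with $\bf L$.} Let $\vp$ be a smooth solution of $\pa_s\vp=L\vp$. Put $\mathsf h=\sH\vp$, $\mathsf u=\sU\vp$, and
\[
\theta=-\frac1{y^2\hr}\int_0^yz^2\hr\,\mathsf h\,dz,\qquad \phi=\mathsf u+\hu'\theta .
\]
These two functions are smooth and odd, and $\mathsf h=-\theta'-(2/y+\hh')\theta$. The linearisation of \eqref{EP} is
\[
(\pa_s+\hv\pa_y)\mathsf h=-(y^2\hr)^{-1}(y^2\hr\,\mathsf u)',\qquad (\pa_s+\hv\pa_y)\mathsf u=-\hu'\mathsf u-\mathsf h'+2\hr\theta .
\]
Integrating the first equation against $y^2\hr$ and using \eqref{ODE} gives $(\pa_s+\hv\pa_y)\theta=\theta+\phi$. The second then gives
\[
(\pa_s+\hv\pa_y)\phi=\theta''+\big(\tfrac2y+\hh'\big)\theta'+\big(-\tfrac2{y^2}+2\hr+(\hh'+\hv\,\hu')'\big)\theta .
\]
Here $2\hr+(\hh'+\hv\,\hu')'=2\hr-\hg'=2\hg/y$. So the injective map $\vp\mapsto(\theta,\phi)$ intertwines $L$ with $\bf L$, and Theorem~\ref{T:MODE} completes the proof.
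\end{proof}

\section{Nonlinear bounds along characteristics}\label{S:NL}

For $\frac12<\nu<1$ let $[\vp]_\nu^2=\iint_{I^2}|\vp(y)-\vp(y')|^2|y-y'|^{-1-2\nu}dy\,dy'$, and let $[\vp]_1=\|\vp'\|_{L^2}$. In this section a constant depends on the time step $S$ only if this is indicated.

\begin{proposition}\label{P:STEP}
There is $C_0$ such that for every $S\ge1$ the following holds. If $\vp_0\in C^\infty(I)$ and $\delta=\|\vp_0\|_\D$ is small enough, depending on $S$, then \eqref{PHI} has a smooth solution on $[0,S]\times I$ with data $\vp_0$, and
\begin{align}
\om_{\vp(s)}(\tau)&\le C_0e^{-\gamma s}\om_{\vp_0}(\tau)+C_S\delta\tau,\label{S1}\\
\|\vp(s)\|_\D&\le2C_0e^{-\gamma s}[\vp_0]_\D+C_S\|\vp_0\|_\infty,\label{S2}\\
\|\vp(s)-e^{sL}\vp_0\|_\infty&\le C_S\,\delta/|\log\delta|,\label{S3}\\
[\vp(s)]_\nu&\le(C_0e^{-\gamma s}+C_{S,\nu}\delta)[\vp_0]_\nu+C_{S,\nu}\delta,\qquad\tfrac12<\nu\le1 .\label{S4}
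\end{align}
\end{proposition}

\begin{proof}
On an interval of existence $[0,s_1]\subset[0,S]$, put
\[
\bar\om=\sup_{s\le s_1}\om_{\vp(s)},\qquad \mu=\sup_{s\le s_1}\|\vp(s)\|_\infty+\int_0^1\bar\om(\tau)\frac{d\tau}\tau,\qquad K(y)=\mu+\frac{\bar\om(|y|)}{|y|}.
\]
The number $\mu$ is continuous in $s_1$. Our bootstrap assumption is that it is small, depending on $S$. By \eqref{AV1}, the quantities $\sA\vp/y$, $\sB\vp/y$ and the $y$-derivatives of $\sH\vp,\sU\vp,G$ are bounded by $CK$.

{\em Step 1: Characteristics.} We have $V(-Y)<0<V(Y)$, and $V\ge c(-1)/2>0$ on $[-1,1]$. So the integral curve $X(s')$ of $V$ with $X(s)=y$ stays in $I$ for $0\le s'\le s$, and it crosses $[-1,1]$ at most once. Hence
\begin{equation}\label{KINT}
\int_0^sK(X(s'))\,ds'\le C_S\mu .
\end{equation}
It follows that $|X(s')-Z_{s-s'}(y)|\le C_S\mu$ and, by \eqref{FLOW}, that $\pa_yX(s')\simeq e^{-\kappa(s-s')}$ with constants independent of $S$. Integrating \eqref{PHI},
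\begin{equation}\label{DUH}
\vp(s,y)=\vp_0(X(0))+\int_0^s(\mathcal K\vp+\mathcal N)(s',X(s'))\,ds' .
\end{equation}
Since $|\mathcal N|\le CK\|\vp\|_\infty$, estimate \eqref{KINT} and Gr\"onwall's inequality give $\|\vp(s)\|_\infty\le C_S\|\vp_0\|_\infty$.

{\em Step 2: A two-point inequality.} For $y\ne y'$ let $\bar y=\max(|y|,|y'|)$ and
\[
\mathcal O_s(y,y')=|\vp(s,y)-\vp(s,y')|+\frac{|y-y'|}{\bar y}\,o_{\vp(s)}(\bar y).
\]
Let $X,X'$ be the characteristics through $(s,y)$ and $(s,y')$. We claim that
\begin{equation}\label{KEY}
|\vp(s,y)-\vp(s,y')|\le Ce^{-\gamma s}|\vp_0(X(0))-\vp_0(X'(0))|+C_S\mu\Big(|y-y'|+\sup_{s'\le s}\mathcal O_{s'}(X(s'),X'(s'))\Big).
\end{equation}
By \eqref{PSI},
\[
\psi(s,y)=E(0)\psi(0,X(0))+\int_0^sE(s')(F-Q)(s',X(s'))\,ds',
\]
where $E(s')=\exp\big(-\int_{s'}^s(d+\widehat\chi'\sU\vp+G)\big)$, the integral being taken along $X$. By Step 1, $E(s')\le Ce^{-\gamma(s-s')}$ and $|\pa_yE|\le C_S$. As a function of $(s,y)$, $F$ satisfies $|F|+|\pa_yF|\le CK$. So its contribution is Lipschitz in $y$ with constant $C_S\mu$, by \eqref{KINT}. For $Q$ we use the identity
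\[
\frac{B^2}y-\frac{B'^2}{y'}=(B-B')\Big(\frac By+\frac{B'}{y'}\Big)-(y-y')\frac By\frac{B'}{y'}
\]
with $B=\sB\vp(y)$ and $B'=\sB\vp(y')$. Together with \eqref{AV1} and \eqref{AV2} it gives
\[
|Q|\le C\mu K,\qquad |Q(s,y)-Q(s,y')|\le C\big(K(y)+K(y')\big)\mathcal O_s(y,y'),
\]
and we integrate these bounds using \eqref{KINT}. Finally, by \eqref{PSIPHI}, the increments of $\psi$ and $\vp$ between $y$ and $y'$ differ by at most $C\mu(|y-y'|+\mathcal O_s(y,y'))$. This proves \eqref{KEY}.

{\em Step 3: Closing the bootstrap.} Subadditivity gives $\mathcal O_s(y,y')\le C\om_{\vp(s)}(|y-y'|)$. So \eqref{KEY} yields
\[
\om_{\vp(s)}(\tau)\le Ce^{-\gamma s}\om_{\vp_0}(\tau)+C_S\mu\,(\tau+\bar\om(\tau)).
\]
For small $\mu$ this implies $\bar\om(\tau)\le C\om_{\vp_0}(\tau)+C_S\mu\tau$, and then \eqref{S1} with $\mu$ in place of $\delta$. We use this for $\tau\le\tau_1$, and $\bar\om\le C_S\|\vp_0\|_\infty$ for $\tau\ge\tau_1$. The result is
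\[
\mu\le C[\vp_0]_\D+C_S\tau_1\mu+C_S(1+|\log\tau_1|)\|\vp_0\|_\infty .
\]
Taking $\tau_1$ small gives $\mu\le C_S\delta$. This closes the bootstrap and proves \eqref{S1}. As \eqref{S1} bounds $\|\pa_y\vp\|_\infty$, the solution continues to time $S$ by Lemma~\ref{L:LOC}(a). The same splitting of the integral, applied to \eqref{S1} with $C_S\tau_1\le C_0e^{-\gamma S}$, gives \eqref{S2}.

{\em Step 4: Comparison with the linear flow.} In \eqref{DUH} drop $\mathcal N$ and replace $X(s')$ by $Z_{s-s'}(y)$. The error is at most $C_S(\mu^2+\bar\om(\mu))$, and the result is the integral equation of $e^{sL}\vp_0$. Since $\bar\om(\mu)|\log\mu|\le\int_\mu^1\bar\om\,d\tau/\tau\le\mu$, Gr\"onwall's inequality gives \eqref{S3}.

{\em Step 5: Sobolev seminorms.} Label each characteristic by its initial position $\alpha$. The labels still in $I$ at time $s$ form an interval $I_s$, which decreases with $s$. The map $I_s\to I$ from label to position is bi-Lipschitz with constant $C_S$. For $\alpha\in\R$ let $\mathcal G_\tau(\alpha)$ be the supremum over $s\le S$ of the oscillation of $\vp(s)$ over the labels in $I_s\cap[\alpha-\tau,\alpha+\tau]$. Let $\mathcal G^0_\tau(\alpha)$ be this oscillation at $s=0$.

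Cutting a label interval $J\subset I_s$ into pieces of length $\tau$ shows that the oscillation of $\vp(s)$ over $J$ is at most $\tau^{-1}\int_{J+[0,\tau]}\mathcal G_\tau$. Suppose that the labels of $y,y'$ lie within $\tau$ of $\alpha$, and take for $J$ the labels of $[-\bar y,\bar y]$. Then $|y-y'|/\bar y\le C_S\tau/(\tau+|J|)$. Taking also for $J$ the interval between the two labels, we find
\[
\mathcal O_s(y,y')\le C_S\,\mathcal M\mathcal G_\tau(\alpha),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Hence \eqref{KEY} gives $\mathcal G_\tau\le C\mathcal G_\tau^0+C_S\mu(\tau+\mathcal M\mathcal G_\tau)$. For $\tau\le2Y$ the function $\mathcal G_\tau$ is bounded and supported in $[-3Y,3Y]$. By the maximal theorem,
\begin{equation}\label{GT}
\|\mathcal M\mathcal G_\tau\|_{L^2}\le C\|\mathcal G^0_\tau\|_{L^2}+C_S\mu\tau .
\end{equation}

Let $\frac12<\nu'<\nu<1$. Morrey's inequality on intervals gives
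\[
\|\mathcal G_\tau^0\|_{L^2}^2\le C_{\nu'}\tau^{2\nu'}\iint_{|y-y'|\le2\tau}\frac{|\vp_0(y)-\vp_0(y')|^2}{|y-y'|^{1+2\nu'}},\qquad\text{so}\qquad \int_0^{2Y}\frac{\|\mathcal G^0_\tau\|^2_{L^2}}{\tau^{1+2\nu}}\,d\tau\le C_\nu[\vp_0]_\nu^2 .
\]
Insert \eqref{KEY} into the definition of $[\vp(s)]_\nu$, with $\alpha=X(0)$ and $\tau=|X(0)-X'(0)|$. After a change of variables the first term contributes at most $Ce^{-\gamma s-\kappa(\nu-1/2)s}[\vp_0]_\nu$. By \eqref{GT} the rest contributes at most $C_{S,\nu}\mu(1+[\vp_0]_\nu)$. This is \eqref{S4}. For $\nu=1$ argue in the same way with the $L^2$ norms of difference quotients, using $\|\mathcal G^0_\tau\|_{L^2}\le2\tau[\vp_0]_1$.
\end{proof}

\section{Proof of the stability theorem}\label{S:MAIN}

Fix $\Omega\in(0,\Omega_1)$. We may assume $\eps>0$. The function $\vp_{\rm in}=f(-1,\cdot)-\hf$ satisfies $\|\vp_{\rm in}\|_{\D[-R,R]}\le C\eps$.

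\subsection{Selection of the collapse time}

Suppose first that $\vp_{\rm in}$ is smooth. Fix $S\ge1$ so large that, with $\Theta=e^{-\Omega S}$,
\[
\|e^{SL}(1-P)\|\le\Theta/2,\qquad 2C_0e^{-\gamma S}\le\Theta/2 .
\]
Let $\mathfrak b(\vp)=\|(1-P)\vp\|_\infty+\beta[\vp]_\D$. Here $\beta>0$ is so small that $\beta C_S(1+\|\Gamma\|_\infty)\le\Theta/4$ and $\beta[\Gamma]_\D\le\frac14$. If $|\mathfrak a(\vp_0)|\le m$ and $\mathfrak b(\vp_0)\le m$, with $m$ small, then \eqref{S2} and \eqref{S3} give
\begin{equation}\label{ITER}
\mathfrak b(\vp(S))\le\tfrac34\Theta m+Cm/|\log m|\le\Theta m,\qquad |\mathfrak a(\vp(S))-e^S\mathfrak a(\vp_0)|\le m .
\end{equation}

In the variables attached to $T$, the data are
\[
\vp^T(0,y)=\vp_{\rm in}((1+T)y)+T\,\Gamma(y)+O_{C^1}(T^2).
\]
Let $m_n=C_1\eps\Theta^n$, with $C_1$ large and then $\eps_0$ small. For $|T|\le2m_0$ we have $\mathfrak b(\vp^T(0))\le m_0$ and $|\mathfrak a(\vp^T(0))-T|\le m_0$.

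We construct nested compact intervals $J_n\subset[-2m_0,2m_0]$ with two properties. First, for $T\in J_n$ the solution exists up to time $nS$, and $\mathfrak b(\vp^T(nS))\le m_n$. Second, $T\mapsto\mathfrak a(\vp^T(nS))$ maps $J_n$ onto $[-m_n,m_n]$. The interval $J_0$ exists by the intermediate value theorem. Given $J_n$, apply \eqref{ITER}. The function $T\mapsto\mathfrak a(\vp^T((n+1)S))$ is continuous on $J_n$ by Lemma~\ref{L:LOC}(a), and its range contains $\pm(e^S-1)m_n$. So some subinterval $J_{n+1}$ is mapped onto $[-m_{n+1},m_{n+1}]$.

Take $T\in\bigcap_nJ_n$. Then $|T|\le C\eps$. By \eqref{S2}, and by iterating \eqref{S1}, for all $s\ge0$,
\begin{equation}\label{DECAY}
\|\vp(s)\|_\D\le C\eps e^{-\Omega s},\qquad \om_{\vp(s)}(\tau)\le Ce^{-\Omega s}\big(\om_{\vp_{\rm in}}(\tau)+\eps\tau\big).
\end{equation}
Since $\sum m_n<\infty$, iterating \eqref{S4} gives $[\vp(s)]_\nu\le C_\nu e^{-\Omega s}([\vp(0)]_\nu+\eps)$ for $\frac12<\nu\le1$. Integers $\nu\ge2$ are treated in Lemma~\ref{L:HIGH}.

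\subsection{Rough data}

In general, extend $\vp_{\rm in}$ by constants outside $[-R,R]$ and mollify it. This increases neither its supremum nor its modulus of continuity. The resulting solutions satisfy \eqref{DECAY} uniformly. They also satisfy $|{\bf D}\vp|\le C(1+\om_{\vp_{\rm in}}(|y|)/|y|)$, so they are equicontinuous in $(s,y)$. Along a subsequence, the collapse times converge and the solutions converge locally uniformly.

By \eqref{INV} and \eqref{AV1}, the rescaled $h,u$ and their first derivatives then converge locally uniformly for $y\ne0$. By \eqref{AV1} and \eqref{DECAY}, the limit is a regular solution in the cone $r\le Y(T-t)$. It satisfies (a) there, as well as (b) and the first part of (c). The Sobolev bounds pass to the limit by lower semicontinuity. With Lemma~\ref{L:SOB} and $\nu=\sigma-1$, they give the rest of (c).

\subsection{Pointwise control in the exterior}

In the region $r\ge Y(T-t)$ put $D_j=\pa_t+(u+j)\pa_r$ for $j=0,\pm1$. There \eqref{EP} is equivalent to the diagonal hyperbolic system
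\[
D_{\pm1}(u\pm h)=\mp2u/r-g,\qquad D_0g=-2ug/r .
\]
The constraint $(r^2g)_r=2r^2e^h$ propagates, because both sides solve the same continuity equation. We use the classical $C^1$ theory of such systems \cite[Chapter 3]{Br}: solutions exist locally and are unique on domains of determinacy, they continue while their $C^1$ norm is bounded, and the differentiated equations hold along characteristics. The interior solution is $C^1$ near $r=Y(T-t)$, and all three characteristics cross this line outwards. So it suffices to prove an a priori bound.

Let $n=e^h$ and $p_\pm=u_r\pm h_r$. Then
\[
D_0u=-h_r-g,\qquad D_0n=-n\Big(u_r+\frac{2u}r\Big),\qquad D_{\pm1}p_\pm=-u_rp_\pm\mp\frac2r\Big(u_r-\frac ur\Big)-2n+\frac{2g}r .
\]
A tilde denotes the difference from the LP solution with collapse time $T$. Put
\[
\ell=\frac r{1+r},\qquad \mathcal Z=\big(\ell\tilde u/r,\ \ell\tilde p_+,\ \ell\tilde p_-,\ \ell^2\tilde n,\ \ell^2\tilde g/r\big),
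\]
and assume that $|\mathcal Z|$ is small. Then $|u|\le C(1+r)$. We may therefore work in $r\le R_1e^{-C_2(t+1)}$, with $C_2$ so large that no characteristic enters through the outer boundary, and let $R_1\to\infty$ at the end.

By \eqref{FAR}, on the LP solution the quantities $u$, $rp_\pm$, $r^2\pa_rp_\pm$, $r^2n$, $r^3\pa_rn$, $rg$ and $r^2\pa_rg$ are bounded. Also $|D_j\log\ell|+|D_j\log r|\le C/\ell$. Subtracting the equations for the two solutions, each component of $\mathcal Z$ satisfies
\[
|D_j\mathcal Z_i|\le C|\mathcal Z|/\ell
\]
along its own characteristic. On the other hand $(T-t)/\ell\le3$, and
\[
D_j\frac{T-t}\ell=-1-\frac1r\cdot\frac{\hv(y)+j+\tilde u}y\le-\frac{c_0}\ell
\]
for some $c_0>0$. Indeed, $(\hv-1)/y$ has a positive lower bound for $y\ge Y$, and $|\tilde u|/y\le3|\mathcal Z|$. So the weight $\mathcal W=\ell^\Omega e^{-N(T-t)/\ell}$ satisfies $D_j\mathcal W\ge(c_0N-C)\mathcal W/\ell$. Fix $N$ large.

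We have $\max_i|\mathcal Z_i|<C_3\eps\mathcal W$ on $r=Y(T-t)$ by \eqref{DECAY}, for some $C_3$. The same holds at $t=-1$ by the hypothesis, \eqref{FAR} and $|T|\le C\eps$. At a first point where $|\mathcal Z_i|=C_3\eps\mathcal W$ we would have $D_j|\mathcal Z_i|<C_3\eps D_j\mathcal W$, which is impossible. Hence $|\mathcal Z|\le C\eps\ell^\Omega$. This closes the bootstrap and proves (a) in the exterior, because $e^{h_{\LP}}\simeq r^{-2}$ there.

Uniqueness follows from Lemma~\ref{L:LOC}(b) on the cones $r\le R_1e^{-C_2(t+1)}$. This proves Theorem~\ref{T:MAIN}.\qed

\section{Breakdown below the Dini threshold}\label{S:SHARP}

In this section the initial time is moved to $0$, and $\eps\le1$. We fix, in this order, a small constant $\eps_1$, large constants $N$ and $M$, and a small radius $r_0\le\eps/3$. The constants $C$, $c_0$ and those in $O(\cdot)$ depend on none of these, nor on $\om$ or $\eps$. Let $\zeta\ge0$ be smooth and supported in $[-1,1]$, with $\zeta(0)=\int\zeta=1$.

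\subsection{The amplifying wave}

The function $\vartheta(x)=(\om(r_0)-\om(|x|))_+$ is convex and nonincreasing for $x\ge0$. Let $\vartheta_{\eta_0}$ be its mollification by $\zeta$ at scale $\eta_0\le r_0$, and put
\[
\vp_1(x)=\frac\eps M\,\vartheta_{\eta_0}(x+r_0+\eta_0),\qquad \Delta(z)=\vp_1(-r_0)-\vp_1(-r_0+z),\quad z\ge0 .
\]
Then $\Delta$ is smooth, concave and nondecreasing, and $0\le\Delta\le\eps\om/M$. As $\eta_0\to0$ it tends to $\eps\om/M$ on $[0,r_0]$. Since $\om$ is concave and not Dini, $\om(\tau)/\tau\to\infty$ as $\tau\to0$. So for each small $r_0$ we can choose $\eta_0$ such that
\begin{equation}\label{CHOICE}
\Delta(r_0)\ge r_0/\eps_1,\qquad \om(r_0)\le\eps_1^2,\qquad \int_0^{r_0}\Delta(z)\frac{dz}z>12 .
\end{equation}

Consider a regular solution on $0\le t\le3r_0$ with smooth data, such that $f(0,\cdot)=\hf+\vp_1$ on $[-r_0,r_0]$. Let $X(t,\alpha)$ solve $X_t=1+u(t,X)$ with $X(0,\alpha)=-r_0+\alpha$, and put $\rr(t)=-X(t,0)$. By Lemma~\ref{L:LOC}, while $\rr>0$ the solution is smooth in the cone $|x|\le\rr(t)$, and it is determined there by $\vp_1$. A star denotes evaluation at $x=-\rr$. We use the time variable $k=\int_0^tdt/\rr$ and write a dot for $\rr D$. Define
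\[
\A=\exp\int_0^kB_*\,dk,\qquad \I=1+\int_0^k\A\,dk,\qquad \lambda=\rr\A^{1/2},\qquad \delta=\A\Delta(\lambda),\qquad \ell=\frac{\Delta(\lambda)}\lambda .
\]
The factor $\A$ will measure the amplification.

\begin{lemma}\label{L:AMP}
There is a finite $k_1$ with $\I(k_1)\Delta(\lambda(k_1))=\eps_1$. On $[0,k_1]$ the function $\I^{1/2}$ is concave, $\I\le(1+k)^2$, $\lambda\le r_0e^{-k/2}$ and $B_*\ge0$. Moreover $f=\hf(0)+O(\eps_1)$ in the cone.
\end{lemma}

\begin{proof}
We work while $\I\Delta(\lambda)\le\eps_1$. Write the points of the cone as $x=X(t,\alpha)=-\rr+z$, with $0\le z\le2\rr$. Our bootstrap assumptions are
\begin{gather}
|f-\hf(0)|\le1,\qquad |\A^{1/2}X_\alpha-1|\le\tfrac12,\qquad |f_x|\le10\,\delta/\rr\ \text{ for }|x|\le\rr/2,\label{B1}\\
|f_*-f-\A\Delta(\A^{1/2}z)|\le\tfrac1{100}\A\Delta(\A^{1/2}z).\label{B2}
\end{gather}
We will prove that $f=\hf(0)+O(\eps_1)$, that $|f_x|\le5\delta/\rr$ for $|x|\le\rr/2$, and that
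\begin{equation}\label{B3}
\A^{1/2}X_\alpha=1+O(\eps_1),\qquad f_*-f=(1+O(\eps_1))\A\Delta(\alpha).
\end{equation}
By concavity of $\Delta$, these bounds improve \eqref{B1} and \eqref{B2}. By \eqref{CHOICE} they hold at $k=0$, with $3$ in place of $5$.

{\em Step 1: Consequences of the assumptions.} The oscillation of $f$ over $[-\rr,\rr]$ is at most $3\delta$. Hence, in the cone,
\begin{equation}\label{GRAD}
|h_x|+|u_x|+|u/x|\le C\delta/\rr,\qquad |g/x|+|g_x|\le C .
\end{equation}
By \eqref{INV}, $B_*=\int_0^2(\frac32-p)\big(f_*-f(t,-\rr+p\rr)\big)dp$. Since $\Delta(p\lambda)/p$ is nonincreasing in $p$,
\[
\int_0^2(\tfrac32-p)\A\Delta(p\lambda)\,dp\ge\tfrac23\A\Delta(\tfrac32\lambda)\int_0^2(\tfrac32-p)p\,dp\ge\tfrac29\delta .
\]
The error allowed by \eqref{B2} contributes at most $\delta/40$. Thus
\begin{equation}\label{BSTAR}
\delta/6\le B_*\le3\delta .
\end{equation}

As $\delta\le\eps_1\A/\I$, the quantity $\A\I^{-1/2}$ is nonincreasing. So $\I^{1/2}$ is concave and $1\le\A\le\I^{1/2}\le1+k$. It follows that $\delta\le\eps_1$ and $\int\delta^2dk\le\eps_1^2\int\A\I^{-3/2}dk\le2\eps_1^2$. The logarithmic derivatives of $\rr$, of $\lambda$ and of $\delta/\ell=\A\lambda$ all equal $-1+O(\eps_1)$. In particular $\ell$ and $\delta/\rr=\A^{3/2}\ell$ are nondecreasing, and both are at least $1/\eps_1$. Furthermore $\frac12\delta\ell\le\delta\dot\ell-\ell\dot\delta=2\delta\dot\ell-\frac d{dk}(\delta\ell)$, so
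\begin{equation}\label{DL}
\int_0^k\delta\ell\,dk\le6\eps_1\ell(k).
\end{equation}
By \eqref{F} and \eqref{GRAD}, $|\dot f|\le C(\delta^2+\rr^2)\le C\delta^2$. Hence $f=\hf(0)+O(\eps_1)$.

{\em Step 2: The region $z\le\rr/2$.} A characteristic in this region has been in it at all earlier times, and $\alpha\le2\A^{1/2}z\le\lambda$. So $\alpha\ell\le\Delta(\alpha)$, and
\[
\big|B\rr/|x|-B_*\big|\le C\big(|f-f_*|+\delta z/\rr\big)\le C\A\Delta(\alpha).
\]
The $k$-integral of the right side is at most $C\I\Delta(\lambda)\le C\eps_1$. Since $D\log X_\alpha=u_x$, identity \eqref{JAC} now gives the first part of \eqref{B3}.

Differentiating \eqref{RIC} in $\alpha$ and using \eqref{GRAD}, we find that $\Lambda_\alpha=X_\alpha\Lambda_x$ satisfies
\[
\dot\Lambda_\alpha=\big(B\rr/|x|-\rr g\big)\Lambda_\alpha+O(X_\alpha\delta^2/\rr),\qquad X_\alpha\delta^2/\rr\le C\A\delta\ell .
\]
By \eqref{DL}, $\Lambda_\alpha/\A=(1+O(\eps_1))\Lambda_\alpha|_{k=0}+O(\eps_1\ell)$. Now $\Lambda_x=e^\chi(f_x+B\chi_x)$, where $|B\chi_x|\le C\delta^2/\rr$ and $\chi=\hf(0)/2+O(\eps_1)$. Initially $f_x=-\Delta'(\alpha)+O(1)$. Therefore
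\[
X_\alpha f_x/\A=-(1+O(\eps_1))\Delta'(\alpha)+O(\eps_1\ell).
\]
Integrating in $\alpha$ gives the second part of \eqref{B3}. At $z=\rr/2$ we have $\alpha\ge\lambda/3$, so $\Delta'(\alpha)\le3\ell$ and $|f_x|\le4\delta/\rr$.

{\em Step 3: The region $z\ge\rr/2$.} Here $\alpha/4\le\lambda\le3\alpha$. So a characteristic stays in this region for a bounded interval of $k$, on which $\delta\le3\A\Delta(\alpha)$. During this interval $\A$ and $X_\alpha$ change by factors $1+O(\eps_1)$, while $f$ and $f_*$ change by $O(\eps_1\A\Delta(\alpha))$. Hence \eqref{B3} persists. For $|x|\le\rr/2$, \eqref{F} and \eqref{DAB} give $|\rr Df_x|\le C\delta^2/\rr$, so $|f_x|\le5\delta/\rr$. This closes the bootstrap.

{\em Step 4: The time $k_1$ is reached.} By \eqref{BSTAR}, $\frac d{dk}\A^{-1}\le-\frac16\Delta(\lambda)\le-\frac16\Delta(r_0e^{-2k})$. If this held for all $k$, it would give $\int_0^{r_0}\Delta\,dz/z\le12$, contrary to \eqref{CHOICE}. Finite values of $k$ correspond to $\rr>0$ and $t<2r_0$. So $\I\Delta(\lambda)$ reaches $\eps_1$.
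\end{proof}

\subsection{Proof of Theorem~\ref{T:SHARP}}

{\em Step 1: The data.} If there is no solution of the kind considered in Lemma~\ref{L:AMP}, put $\vp_2=0$. Otherwise let $\eta=\lambda(k_1)$ and
\[
\vp_2(x)=\eps\,\om(\eta)\,\zeta\Big(\frac{x+r_0+\eta}\eta\Big).
\]
This pulse vanishes on $[-r_0,r_0]$. Let $\vp_{\rm in}=\vp_1+\vp_2+\vp_3$, where $\vp_3$ is a combination of two fixed smooth functions supported in $[1,2]$, chosen so that $\int\vp_{\rm in}=\int x\vp_{\rm in}=0$. Its coefficients are $O(r_0)$. The pair $(\tilde h_0,\tilde u_0)=(\sH\vp_{\rm in},\sU\vp_{\rm in})$ is smooth and supported in $r\le2$. By concavity of $\om$, its $\X^\om_3$ norm is at most $C\eps$ when $r_0$ is small.

By convexity, $\vartheta=\int(p-|x|)_+\,d\mathfrak m(p)$ for a positive measure with $\int p\,d\mathfrak m=\om(r_0)$. Also $\|(p-|x|)_+\|_{\dot H^{1/2}}=Cp$. Hence $\|\vp_{\rm in}\|_{\dot H^{1/2}}\le C(\om(r_0)+r_0)$. Lemma~\ref{L:SOB} and the compact support give the $H^{3/2}$ bound. The constant in $C\eps$ is removed by decreasing $\eps$.

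Suppose that these data have a regular solution up to time $3r_0$. Then Lemma~\ref{L:AMP} applies to it, with the same $k_1$. Let $k_2=k_1/N$. Since $(1+k_1)^2\ge\eps_1/\om(r_0)$, we have $k_2\to\infty$ as $r_0\to0$.

{\em Step 2: The pulse stays thin.} Let $\rr_1=-X(t,-\eta)$ and
\[
\mathcal E=\frac{\rr_1-\rr}\rr+\sup_{-\rr_1\le x\le-\rr}|w-w_*| .
\]
Initially $\mathcal E\le C\eta/r_0\le Ce^{-k_1/2}$. Assume that $\rr_1\le2\rr$, and that $|w-\hf(0)|\le\frac14$ for $\rr\le|x|\le\rr_1$. Then $|u|\le\frac14$ and $|Dw|\le C/\rr$ there.

The backward characteristic from a point $x\in[\rr,\rr_1]$ meets the curve $x=\rr$, or the initial line, within time $\rr_1-\rr$. Along these two curves the derivative of $w$ is $O(1/\rr)$. So $|w(t,x)-w(t,\rr)|\le C\mathcal E$. Consequently $h,u,g$ on $[-\rr_1,-\rr]$ differ from $h_*,u_*,g_*$ by $O(\mathcal E)$. The equations $Dw=-2u/x-g$ and $X_t=1+u$ now give $\mathcal E(k)\le\mathcal E(0)+C_4\int_0^k\mathcal E$. Choose $N=2C_4+2$. Then $\mathcal E\le Ce^{-k_2}$ on $[0,k_2]$, and the assumptions are recovered for small $r_0$.

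{\em Step 3: The pulse breaks.} By Lemma~\ref{L:LOC}(c) the solution is smooth for $|x|\le\rr_1$ and $k\le k_2$. Let $q=\Lambda(t,-\rr_1)-\Lambda_*$. By \eqref{RIC} and Step 2,
\[
\dot q=\tfrac12e^{-\chi_*}q^2+(B_*-\rr g_*)q+O(e^{-k_2})(1+q^2),
\]
where $B_*\ge0$ and $g_*\le0$. Concavity of $\I^{1/2}$ gives $\I(k_1)\le N^2\I(k_2)$. So
\[
\eps\om(\eta)\ge M\Delta(\eta)=\frac{M\eps_1}{\I(k_1)}\ge\frac{M\eps_1}{N^2\I(k_2)} .
\]
At time $0$ we have $q(0)\ge2c_0\eps\om(\eta)-C\eta/r_0$. Since $\I(k_2)\le(1+k_2)^2$, the exponentially small errors are negligible for small $r_0$. We obtain
\[
q(0)\ge\frac{c_0M\eps_1}{N^2\I(k_2)},\qquad \dot q\ge c_0q^2+B_*q\quad\text{whenever }q\ge q(0).
\]
Thus $q$ increases on $[0,k_2]$, and $\frac d{dk}(\A/q)\le-c_0\A$. Integrating,
\[
\tfrac12c_0\I(k_2)\le c_0(\I(k_2)-1)\le\frac1{q(0)}\le\frac{N^2}{c_0M\eps_1}\I(k_2).
\]
This is false once $M>2N^2/(c_0^2\eps_1)$.\qed

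\appendix

\section{Local theory}\label{A:LOC}

Let $\rr\in C^1[t_0,t_1]$ be positive, and let $\mathcal C=\{t_0\le t\le t_1,\ |x|\le\rr(t)\}$. We call $\mathcal C$ {\em causal} for a solution if $\rr'\le u(t,\rr)-1$, and {\em strictly causal} if the inequality is strict. Backward characteristics stay in a causal cone.

\begin{lemma}\label{L:LOC}
(a) Smooth data with $\rr'(t_0)<u(t_0,\rr(t_0))-1$ have a smooth solution of \eqref{F} in $\mathcal C$ for a short time. It continues while $\|f\|_{C^1}$ is bounded and strict causality holds uniformly. Solutions that are bounded in $C^1$ depend continuously on their data in the supremum norm.

(b) Two regular solutions with the same data agree in any cone that is causal for one of them.

(c) A regular solution on $[t_0,t_1]\times[0,\infty)$ with smooth data is smooth in any cone with $\rr'=u(t,\rr)-1$.
\end{lemma}

\begin{proof}
(a) We have $A/x=\int_0^1A_x(px)\,dp$, and similarly for $B$. So \eqref{DAB} and the product estimate give
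\begin{equation}\label{TAME}
\|AB/x\|_{W^{j,p}}\le C_j\|f\|_{C^1}\|f\|_{W^{j,p}},\qquad j\ge1,\quad p\in\{2,\infty\}.
\end{equation}
On bounded sets of $C^1$, the right side of \eqref{F} and the speed $1+\sU f$ are Lipschitz functions of $f$ in the supremum norm. The usual iteration along characteristics is therefore bounded in each $C^j$ and contracts in $C^0$. The same estimates give the continuation criterion and the continuous dependence.

(b) Let $\mathcal F=xw+\int_0^xu\,dz-\int_{t_0}^th(t',0)\,dt'$. This function is continuous. For $x\ne0$, system \eqref{EP} gives
\[
\mathcal F_x=f,\qquad \mathcal F_t+\mathcal F_x=-uB-\tfrac12u^2-2\int_0^xze^h\,dz .
\]
Moreover $xh=\mathcal F_{\rm odd}$ and $xu=\mathcal F_{\rm even}-\sH\mathcal F$. Let the cone be causal for the first solution, and let a tilde denote the first solution minus the second. Then $|x|(|\tilde h|+|\tilde u|)\le C\|\tilde{\mathcal F}(t)\|_\infty$, and
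\[
(\pa_t+(1+u_1)\pa_x)\tilde{\mathcal F}=u_1(\tilde h+2\tilde u)-\tilde u\Big(B_2+\frac{u_1+u_2}2\Big)-2\int_0^xz(e^{h_1}-e^{h_2})\,dz .
\]
The right side is at most $C(1+K(|x|))\|\tilde{\mathcal F}(t)\|_\infty$, with $K\in L^1$. Backward characteristics exist by Peano's theorem, and their speed is at least $\frac12$ near $x=0$. So the integral of $C(1+K)$ along them is at most $\frac12$ on all sufficiently short time intervals. Hence $\tilde{\mathcal F}=0$.

(c) Enlarge the cone slightly to a strictly causal one. By (b), the solution agrees there with the smooth solution of (a), as long as the latter exists. By \eqref{F} and \eqref{DAB}, $|Df_x|\le C(1+K(|x|))(1+\|f_x(t)\|_\infty)$. Integrating over short time intervals as in (b) bounds $\|f_x\|_\infty$. So the smooth solution exists up to $t_1$.
\end{proof}

\section{Sobolev norms}

\begin{lemma}\label{L:SOB}
For $\sigma\ge1$ and radial $(h,{\bf u})\in H^\sigma(\R^3)$ we have $\|(h,{\bf u})\|_{\dot H^\sigma(\R^3)}\simeq\|f\|_{\dot H^{\sigma-1}(\R)}$. Also $\|(h,{\bf u})\|_{H^\sigma(B_R)}\simeq\|f\|_{H^{\sigma-1}(-R,R)}$. For $\sigma>\frac32$, the number $\eps$ in Theorem~\ref{T:MAIN} is at most $C_\sigma$ times the $H^\sigma(\R^3)$ norm of the perturbation.
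\end{lemma}

\begin{proof}
If $v$ is a radial function on $\R^3$ with Fourier transform $v^\wedge$, the one-dimensional Fourier transform of $xv(|x|)$ is a constant multiple of $\xi v^\wedge(|\xi|)$. Now $f=\pa_x(xh)+x\,{\rm div}\,{\bf u}$. The two terms have opposite parity, and $\bf u$ is curl-free. This gives the first claim.

For the second, one inequality follows by taking a radial extension of $(h,{\bf u})$. For the other, extend $f$ to a function with fixed compact support and $\int f=\int xf=0$. Then $\sH f$ and $\sU f$ have compact support, and Poincar\'e's inequality controls their $L^2$ norms. The last claim follows from \eqref{INV}, \eqref{AV1} and the embedding of $H^{\sigma-1}(\R)$ in a space of bounded H\"older functions.
\end{proof}

\begin{lemma}\label{L:HIGH}
Let $\nu\ge2$ be an integer, and let $\vp$ be a smooth solution of \eqref{PHI} that satisfies \eqref{DECAY}. Then $\|\vp(s)\|_{H^\nu(I)}\le Ce^{-\Omega s}$, where $C$ depends only on $\nu$ and on bounds for $\|\vp_{\rm in}\|_{C^1}$ and $\|\vp(0)\|_{H^\nu}$.
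\end{lemma}

\begin{proof}
By \eqref{DECAY}, $\|\vp(s)\|_{C^1}\le Ce^{-\Omega s}$. With \eqref{TAME}, the standard energy estimate for \eqref{PHI} bounds $\|\vp\|_{H^\nu}$ on bounded time intervals. So we may assume that $s$ is large.

Let $\mathcal R$ denote any function with $\|\mathcal R\|_{L^2}\le C\|\vp\|_{H^{\nu-1}}+C\|\vp\|_{C^1}\|\vp\|_{H^\nu}$, and let $\Psi=\pa_y^\nu\psi$. By \eqref{PSIPHI}, \eqref{PSI}, \eqref{TAME} (which holds equally for $B^2/x$) and Moser's inequalities,
\[
\Psi=\pa_y^\nu\vp+\mathcal R,\qquad {\bf D}\Psi+(d+\nu c')\Psi=\pa_y^\nu F_1\vp+\mathcal R .
\]
Let $J=(-\tau,\tau)$ with $\tau\le1$. Minkowski's inequality in \eqref{INV} gives $\|\pa_y^\nu F_1\vp\|_{L^2(J)}\le C_5\|\Psi\|_{L^2(J)}+\|\mathcal R\|_{L^2}$, with $C_5$ independent of $\tau$. Outside $J$ the $L^2$ norm is at most $C_\tau\|\vp\|_{H^{\nu-1}}$.

Define a positive weight $W$ by $W(0)=1$ and
\[
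d+(\nu-\tfrac12)c'-\frac{cW'}{2W}=\gamma+(\nu-\tfrac12)\kappa+2C_5{\bf 1}_J .
\]
The terms without $W$ cancel at the simple zero $-y_*$ of $c$, so $W'/W$ is bounded uniformly in $\tau$. Fix $\tau$ so small that $\sup_JW\le2\inf_JW$. In the energy identity for $\mathcal E=\int_IW\Psi^2$, the boundary terms have the good sign, and the damping $2C_5{\bf 1}_J$ absorbs the top-order term on $J$. Interpolating $H^{\nu-1}$ between $H^\nu$ and $L^\infty$, we get $\mathcal E'\le-2\gamma\mathcal E+C\|\vp\|_\infty^2$ for large $s$. Since $\Omega<\gamma$, the claim follows.
\end{proof}

\end{document}
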